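# Fully nonlinear nonlocal parabolic equations with general Lévy measures: $C^{1,\alpha}$ regularity without a Krylov–Safonov estimate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove interior regularity of order $\min\{\sigma,1+\alpha\}$ for translation invariant fully nonlinear parabolic equations of order $\sigma\in(0,2)$. The Lévy measures are only assumed to satisfy scale invariant moment bounds. They may be nonsymmetric, singular, or purely atomic. We also show that the Krylov–Safonov estimate, on which the previous $C^{1,\alpha}$ results rest, is false in this class. This answers a question of Fernández-Real and Ros-Oton.

## 1. Introduction

### Setting

Let $\mathcal G=\mathcal G_\sigma(\lambda,\Lambda)$ be the class of operators
$$L\varphi(x)=b\cdot\nabla\varphi(x)+\int\big(\varphi(x+y)-\varphi(x)-1_{B_1}(y)\,y\cdot\nabla\varphi(x)\big)\,\nu(dy),$$
where $b\in\mathbb R^n$ and $\nu$ is a nonnegative measure on $\mathbb R^n\setminus\{0\}$ such that, for all $r>0$ and $|e|=1$,
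$$\int\min\{1,|y|^2/r^2\}\,d\nu\le\Lambda r^{-\sigma},\tag{G1}$$
$$\int_{B_r}(e\cdot y)_+^2\,d\nu\ge\lambda r^{2-\sigma},\tag{G2}$$
$$\Big|b+\int y\,(1_{B_r}-1_{B_1})\,d\nu\Big|\le\Lambda r^{1-\sigma}.\tag{G3}$$
We call $L$ symmetric if $\nu$ is even and $b=0$. In that case (G3) is automatic, and (G1)–(G2) say exactly that the Fourier symbol of $-L$ is comparable to $|\xi|^\sigma$ [FR1, FR2]. The one-sided form of (G2) comes from [IS].

Put $M^+=\sup_{L\in\mathcal G}L$ and $M^-=\inf_{L\in\mathcal G}L$. An operator $I$ is *elliptic with respect to $\mathcal G$* if
$$M^-(\varphi_1-\varphi_2)(x)\le I\varphi_1(x)-I\varphi_2(x)\le M^+(\varphi_1-\varphi_2)(x)$$
for all bounded continuous $\varphi_1,\varphi_2$ that are $C^2$ near $x$. We study
$$u_t-Iu=f\quad\text{in }Q_1=B_1\times(-1,0],\tag{1}$$
with $I$ translation invariant.

### Previous results

Let $\mathcal L_0$ be the class of symmetric operators with kernels comparable to $(2-\sigma)|y|^{-n-\sigma}$. Caffarelli and Silvestre [CS] proved elliptic $C^{1,\alpha}$ estimates for regular kernels in $\mathcal L_0$. Kriventsov [K] removed the regularity assumption for $\sigma>1$. Serra [S] proved that bounded solutions of (1), for $I$ elliptic with respect to $\mathcal L_0$, are $C^\beta$ in space and $C^{\beta/\sigma}$ in time for all $\beta<\min\{\sigma,1+\alpha\}$.

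The most general extension known to us is due to Schwab and Silvestre [SS, Theorem 8.1], for $\sigma>1$. They allow nonsymmetric kernels with an averaged upper bound. However, they require a density of at least $\lambda(2-\sigma)|y|^{-n-\sigma}$ on a fixed proportion of every annulus. For kernels comparable to that of the fractional Laplacian, Chang-Lara and Kriventsov [CK] obtained further time regularity, and Vivas [V] reached the endpoint $C^\sigma$ for a class of elliptic equations. All these results rest on a Hölder estimate of Krylov–Safonov type for equations with measurable coefficients [CS, CD, SS].

For singular measures, the Ishii–Lions method gives Hölder exponents below one if the measures charge narrow cones around every direction [BCI]. For general symmetric measures there is a *linear* theory, with constant coefficients or coefficients of small oscillation [RS, FR1, FR2]. The Krylov–Safonov estimate for the symmetric operators in $\mathcal G$ is posed as an open question in [FR1].

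### New results

A constant is *universal* if it depends only on $n,\sigma_0,\lambda,\Lambda$.

**Theorem 1.** *Let $\sigma_0\in(0,2)$ and $0<\lambda\le\Lambda$. There are universal $\alpha\in(0,1)$ and $C$ with the following property. Let $\sigma\in[\sigma_0,2)$, and let $I$ be translation invariant and elliptic with respect to $\mathcal G_\sigma(\lambda,\Lambda)$, with $I0=0$. Let $f$ be continuous, and let $u$ be a viscosity solution of (1) that is bounded on $\mathbb R^n\times(-1,0]$. Put*
$$\beta=\min\{\sigma,1+\alpha\},\qquad C_0=\sup|u|+\sup|f|.$$
*Then, for $x\in B_{1/2}$, $h\in\mathbb R^n$ and distinct $s,t\in[-1/2,0]$,*
$$|u(x+h,t)+u(x-h,t)-2u(x,t)|\le CC_0|h|^\beta,\tag{2}$$
$$|u(x,t)-u(x,s)|\le CC_0|t-s|\Big(1+\int_{|t-s|^{1/\sigma}}^1\rho^{\beta-\sigma-1}\,d\rho\Big).\tag{3}$$
*If $u$ is uniformly continuous on $\mathbb R^n\times(-1,0]$ and $\theta\in(0,1]$, then (2) and (3) also hold with*
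$$\beta=\min\{\sigma+\theta,1+\alpha\},\qquad C_0=\sup_t\big(\|u(\cdot,t)\|_{C^{0,\theta}(\mathbb R^n)}+\|f(\cdot,t)\|_{C^{0,\theta}(B_1)}\big).$$

We refer to the first statement as the case $\theta=0$. The theorem improves on the known results in two ways.

**The class.** The class $\mathcal G$ contains $\mathcal L_0$ and the kernels of [SS], uniformly as $\sigma\to2$. No absolutely continuous part and no cone condition is needed. For example, the theorem applies to
$$Iu=\inf_j\sup_k\sum_{i=1}^n-\big(-\partial^2_{v_i^{jk}}\big)^{\sigma/2}u,\qquad |v_i^{jk}|=1,\quad|\det(v^{jk}_1,\dots,v^{jk}_n)|\ge c>0.$$

**The exponent.** There is no loss of $\varepsilon$. Estimate (2) means $C^\beta$ regularity if $\beta\ne1$, and Zygmund regularity if $\beta=1$. Estimate (3) gives $C^{\beta/\sigma}$, log-Lipschitz or Lipschitz regularity in time, according as $\beta<\sigma$, $\beta=\sigma$ or $\beta>\sigma$.

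Testing with $u=\cos(\xi\cdot x)$ and a symmetric linear $I$ shows that the exponent $\sigma+\theta$ cannot be increased. It also shows that an estimate with this exponent forces the symbol to be at least $c|\xi|^\sigma$ for large $\xi$.

Our $\alpha$ is obtained by compactness and is not explicit. For $\sigma>1+\alpha$ we do not claim that the additional time regularity of [CK] extends to $\mathcal G$.

The second result answers the question of [FR1] in the negative. In particular, Theorem 1 cannot be proved by the usual route.

**Theorem 2.** *For every $n\ge1$ and $\sigma\in(0,2)$ there are $\lambda,\Lambda>0$, functions $u_K\in C^2(\mathbb R^n)$ with $|u_K|\le2$, and symmetric operators $L_{K,x}\in\mathcal G_\sigma(\lambda,\Lambda)$ depending continuously on $x\in B_1$, such that*
$$L_{K,x}u_K(x)=0\quad\text{in }B_1,\qquad\lim_{K\to\infty}\operatorname{osc}_{B_r}u_K=1\quad\text{for every }r\in(0,1).$$

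### Method

In the proof of (2), we use the equation only through one property of the increments $u(\cdot+h)-u$: if an increment is below its supremum on a whole ball, it is below its supremum at later times (Section 3).

An algebraic identity produces such a ball, and this yields Hölder and Lipschitz bounds (Section 4). Here we use the two-point maximization of Ishii and Lions [IL], but we never differentiate the modulus of continuity. Lebesgue's differentiation theorem then produces a ball on which the gradient is nearly constant, which gives a Liouville theorem (Section 5). This use of points of differentiability is reminiscent of [ASS]. We conclude by the blow-up method of Serra [S].

## 2. Preliminaries

Fix $\gamma=\sigma_0/4$. For $z=(x,t)$ write
$$\|z\|=\max\{|x|,|t|^{1/\sigma}\},\qquad\psi(z)=1+\|z\|^\gamma,\qquad\Delta_hv(x,t)=v(x+h,t)-v(x,t).$$
The function $\|z\|^\gamma$ is subadditive, so $\psi(z+z')\le\psi(z)\psi(z')$. Let $\mathbb H=\mathbb R^n\times(-\infty,0]$ and $Q_r=B_r\times(-r^\sigma,0]$. We use the convention $0^0=1$.

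The class $\mathcal G$ is invariant under the rescaling $L\mapsto r^\sigma L[\varphi(\cdot/r)](r\,\cdot)$. By (G1) and (G3),
$$\nu(\mathbb R^n\setminus B_r)\le\Lambda r^{-\sigma},\qquad\int_{|y|\ge1}|y|^\gamma d\nu\le C,\qquad|L\varphi|\le Cr^{-\sigma}\sum_{k=0}^2r^k\|D^k\varphi\|_\infty.\tag{4}$$

Let $U$ be a ball and $T=(T_1,T_2]$. Let $u$ be bounded on $\mathbb R^n\times T$ and continuous in $U\times T$. A *test function* at $z_0=(x_0,t_0)$ is a bounded continuous function on some strip $\mathbb R^n\times(t_0-\varepsilon,t_0]$ that is $C^2$ in $x$ and $C^1$ in $t$ near $z_0$. We write $u_t-Iu\le f$ in $U\times T$ if $(\varphi_t-I\varphi)(z_0)\le f(z_0)$ whenever $z_0\in U\times T$ and $\varphi\ge u$ is a test function with $\varphi(z_0)=u(z_0)$. Supersolutions and solutions are defined accordingly.

Solutions in the sense of [S] are solutions in this sense, by the usual replacement of $\varphi$ by a polynomial in a tiny cylinder. For a constant $A\ge0$, we call $w$ an *$A$-subsolution* if $w_t-M^+w\le A$.

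The next lemma is standard for $\mathcal L_0$ [CS, CD].

**Lemma 3.**

*(a) Suppose $u_t-Iu\le f$ in $B_r\times T$. If $\tilde u=u$ on $B_{r+s}\times T$ and $|\tilde u-u|\le B$, then $\tilde u_t-I\tilde u\le f+CBs^{-\sigma}$ in $B_r\times T$. The analogous statement holds for supersolutions.*

*(b) Let $u,v$ be bounded and uniformly continuous on $\mathbb R^n\times T$. Suppose $u_t-Iu\le f_1$ and $v_t-Iv\ge f_2$ in $U\times T$, with $f_1,f_2$ continuous. Then $(u-v)_t-M^+(u-v)\le f_1-f_2$ in $U\times T$.*

*Proof.* (a) Let $\zeta(x)\in[0,1]$ be continuous, equal to $0$ on $B_{r+s/2}$ and to $1$ outside $B_{r+s}$. If $\varphi$ touches $\tilde u$ from above in $B_r\times T$, then $\varphi+B\zeta$ touches $u$. Now use ellipticity and (4).

(b) Let $\varphi$ touch $u-v$ from above at $z_0$, on a strip $\mathbb R^n\times[t_0-\varepsilon,t_0]$. Add $\eta\min\{1,|x-x_0|^2\}+(t-t_0)^2$ to $\varphi$; we let $\eta\to0$ at the end. By uniform continuity, for large $j$ the function
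$$u(z)-v(z')-\varphi(z)-j|z-z'|^2$$
attains its maximum $m_j$ at points $z_j,z_j'$ of the strip, and both tend to $z_0$.

Let $\chi\in C_c^\infty(B_s)$ satisfy $0\le\chi\le1$ and $\chi=1$ near $0$. The functions
$$\varphi_1(z)=\chi(x-x_j)\big[m_j+v(z_j')+\varphi(z)+j|z-z_j'|^2\big]+(1-\chi(x-x_j))u(z),$$
$$\varphi_2(z)=\chi(x-x_j')\big[u(z_j)-\varphi(z_j)-m_j-j|z_j-z|^2\big]+(1-\chi(x-x'_j))v(z)$$
touch $u$ from above at $z_j$ and $v$ from below at $z_j'$, respectively. We have $\partial_t\varphi_1(z_j)-\partial_t\varphi_2(z_j')=\varphi_t(z_j)$. By maximality,
$$\varphi_1(x_j+y,t_j)-\varphi_2(x_j'+y,t_j')\le m_j+j|z_j-z_j'|^2+\varphi(x_j+y,t_j)+2j|y|^2\chi(y),$$
with equality at $y=0$. Translation invariance, ellipticity and (G1) give
$$\varphi_t(z_j)-M^+\varphi(z_j)\le f_1(z_j)-f_2(z_j')+2j\Lambda s^{2-\sigma}.$$
By (G1) and (G3), $M^+\varphi$ is continuous at $z_0$. Let $s\to0$, then $j\to\infty$, then $\eta\to0$. ∎

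## 3. Expansion of positivity

**Lemma 4.** *There are universal $R_0,q\ge1$ and $c_*,C_*>0$ with the following property. Let $w$ be bounded and continuous on $\mathbb R^n\times[t_0-r^\sigma,t_0]$, and an $A$-subsolution in*
$$\mathcal C=B_{R_0r}(x_0)\times(t_0-r^\sigma,t_0].$$
*Let $m\in\mathbb R$, $E,g\ge0$, $\delta\in(0,1]$ and $|x_1-x_0|\le r$. If*
$$\begin{aligned}&w\le m+E(|x-x_0|/r)^\gamma&&\text{on }\mathbb R^n\times[t_0-r^\sigma,t_0],\\&w\le m-g&&\text{on }B_{\delta r}(x_1)\times\{t_0-r^\sigma\},\end{aligned}\tag{5}$$
*then*
$$w\le m-c_*\delta^qg+C_*E+Ar^\sigma\quad\text{on }B_r(x_0)\times[t_0-r^\sigma/2,t_0].\tag{6}$$

*Proof.* **Step 1.** Let $p(x)=(1-|x|^2)_+^3$. We claim that for a universal $q\ge1$,
$$M^-p\ge\tfrac{18}{\sigma_0}|\nabla p|-qp\quad\text{in }\mathbb R^n.\tag{7}$$
This is clear for $|x|\ge1$. For $|x|<1$, put $d=1-|x|^2$ and $\ell=-2x\cdot y-|y|^2$. Since $(d+\ell)_+^3\ge d^3+3d^2\ell+3d\ell_+^2$,
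$$p(x+y)-p(x)-y\cdot\nabla p(x)\ge3d\ell_+^2-3d^2|y|^2.$$
Also $p(x+y)-p(x)\ge-d^3$ and $|\nabla p(x)|\le6d^2$. Hence, for $L\in\mathcal G$,
$$Lp(x)-\tfrac{18}{\sigma_0}|\nabla p(x)|\ge3d\int_{B_1}\ell_+^2\,d\nu-Cd^2.$$
If $|x|\ge1/2$ and $e=-x/|x|$, then $\ell_+^2\ge\frac12(e\cdot y)_+^2-|y|^4$. With $s^2=\lambda/(4\Lambda)$ we get
$$\int_{B_s}\ell_+^2\,d\nu\ge s^{2-\sigma}(\lambda/2-\Lambda s^2)\ge s^2\lambda/4.$$
So $Lp-\frac{18}{\sigma_0}|\nabla p|\ge0$ when $d$ is below a universal constant $d_0$. For $d\ge d_0$ it is at least $-Cd^3/d_0$. This proves (7).

**Step 2.** We may assume $r=1$, $(x_0,t_0)=0$ and $m=0$. Set
$$R(t)=\big(\delta^\sigma+18(t+1)\big)^{1/\sigma},\qquad\Phi(x,t)=\Big(\frac{\delta}{R(t)}\Big)^qp\Big(\frac{x-x_1}{R(t)}\Big),\qquad R_0=19^{1/\sigma_0}+2.$$
Since $R'/R=18\sigma^{-1}R^{-\sigma}$, inequality (7) and scaling give $\Phi_t\le M^-\Phi$. For $t\in[-1,0]$, the function $\Phi(\cdot,t)$ vanishes outside $B_{R_0-1}$. For $t\ge-1/2$ we have $R(t)\ge3$, so $\Phi\ge c_*\delta^q$ on $B_1\times[-1/2,0]$.

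Let $\tau(x)=\min\{E(|x|^\gamma-R_0^\gamma)_+,\sup|w|\}$. By (4), $M^+\tau\le CE$ in $B_{R_0-1}$. For $A'>A+CE$ put
$$\Psi=R_0^\gamma E+\tau-g\Phi+A'(t+1).$$
Then $\Psi_t-M^+\Psi>A$ in $B_{R_0-1}\times(-1,0]$. Moreover $w\le\Psi$ at $t=-1$ and outside $B_{R_0-1}$. A positive maximum of $w-\Psi$ would contradict the definition of a subsolution. Thus $w\le\Psi$, and (6) follows on letting $A'\downarrow A+CE$. ∎

We fix these constants from now on.

**Definition.** Let $\sigma\in[\sigma_0,2]$ and $D\subset\mathbb H$. A continuous function $w$ on $\mathbb H$ *has property $P(A)$ in $D$* if (5) implies (6) for all choices of the parameters with $\mathcal C\subset D$. A continuous function $v$ on $\mathbb H$ is *entire* if $\pm\Delta_hv$ have $P(0)$ in $\mathbb H$ for every $h$.

No operator appears in this definition, and $\sigma=2$ is allowed. Entire functions remain entire under parabolic dilations, translations by points of $\mathbb H$, multiplication by constants, and addition of $a\cdot x+c(t)$ with $c$ continuous.

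**Lemma 5.** *Suppose $\pm w$ have $P(A)$ in $\mathcal C$, and*
$$|w(x,t)-w(x_0,t)|\le E\big(1+(|x-x_0|/r)^\gamma\big)\quad\text{on }\mathbb R^n\times[t_0-r^\sigma,t_0].$$
*Then the oscillation of $w(x_0,\cdot)$ on $[t_0-r^\sigma,t_0]$ is at most $C(E+Ar^\sigma)$.*

*Proof.* Normalize so that $r=1$, $(x_0,t_0)=0$ and $w(0,-1)=0$. Let $S=w(0,t_1)$ be the maximum of $w(0,\cdot)$ on $[-1,0]$, and suppose $S>E$. Apply $P(A)$ at $(0,t_1)$ with radius $(t_1+1)^{1/\sigma}\le1$ and with $\delta=1$, $x_1=0$, $m=S+E$, $g=S-E$. This gives
$$S\le S+E-c_*(S-E)+C_*E+A,$$
so $S\le C(E+A)$. The same argument applies to $-w$. ∎

## 4. The two-ball argument

Fix an integer $J\ge4/\gamma$.

**Lemma 6.** *Let $\mu\in\{0,\frac1J,\dots,\frac{J-1}J\}$ and $\mu'=\mu+\frac1J$. Let $v$ be continuous on $\mathbb H$. Suppose that for all $|h|\le1$ the functions $\pm\Delta_hv$ have $P(|h|^\mu)$ in $Q_1$, and*
$$|\Delta_hv|\le|h|^\mu\psi\quad\text{on }\mathbb R^n\times[-1,0].$$
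*Then $|\Delta_hv(0)|\le C|h|^{\mu'}$ for $|h|\le1$, with $C$ universal.*

*Proof.* Put $\varepsilon=\gamma/(4q)$. Define an increasing function on $[0,1]$ by
$$\omega(r)=r^{\mu'}\quad\text{if }\mu'<1,\qquad\omega(r)=2r-r^{1+\varepsilon/2}\quad\text{if }\mu'=1.$$
Given $r$, let $\delta=r^\varepsilon$, $r_+=2r+2\delta r$ and $r_-=2\delta r$. There are universal $r_0,c>0$ such that, for $0<r\le r_0$, we have $r_+\le1$ and
$$r_+^\mu+r_-^\mu\le2r^\mu,\qquad\omega(r_+)+\omega(r_-)\le2\omega(r)-2c\,r^{\mu'+\varepsilon/2}.\tag{8}$$
For exponents $a\in(0,1)$ this follows from $(2+2\delta)^a+(2\delta)^a\to2^a<2$. The first inequality is trivial for $\mu=0$. For $\mu'=1$, the second follows from
$$\omega(r)-\tfrac12\big(\omega(r_+)+\omega(r_-)\big)\ge(2^{\varepsilon/2}-1)r^{1+\varepsilon/2}-4r^{1+\varepsilon}.$$
We decrease $r_0$ so that $\mathcal C\subset Q_1$ whenever $(x_0,t_0)\in Q_{1/2}$ and $r\le r_0$.

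Let $K\ge1/\omega(r_0)$ be a large universal constant. We show that
$$\Theta(z,h)=\Delta_hv(z)-K\omega(|h|)-4|h|^\mu\|z\|^\gamma\le0$$
for $z\in\mathbb R^n\times[-1,0]$ and $|h|\le1$. Applied to $\pm v$ at $z=0$, this proves the lemma.

By hypothesis, $\Theta\le0$ if $\|z\|\ge1/2$, if $|h|\ge r_0$, or if $h=0$. So if the claim fails, $\Theta$ has a positive maximum $\Theta_0$ at some $(z_0,h)$ with $z_0=(x_0,t_0)\in Q_{1/2}$ and $r=|h|\in(0,r_0)$. Set
$$G(s)=\Theta_0+K\omega(s)+4s^\mu\|z_0\|^\gamma.$$
Then
$$\Delta_hv(z_0)=G(r),\qquad\Delta_kv(z)\le G(s)+4s^\mu\|z-z_0\|^\gamma\quad\text{for }|k|\le s\le1.\tag{9}$$

Consider the time $t_0-r^\sigma$, which we omit from the notation. For $x\in B_{\delta r}(x_0)$ and $x'\in B_{\delta r}(x_0+h)$,
$$\Delta_hv(x)+\Delta_hv(x')=\big[v(x'+h)-v(x)\big]+\big[v(x+h)-v(x')\big].$$
The two brackets are increments of lengths at most $r_+$ and $r_-$. By (9) and (8), their sum is at most
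$$G(r_+)+G(r_-)+2C_1r^{\mu+\gamma}\le2(m-g),$$
where $C_1\ge4$ is universal and
$$m=G(r)+C_1r^{\mu+\gamma},\qquad g=cKr^{\mu'+\varepsilon/2}.$$
Since $x$ and $x'$ vary independently, $\Delta_hv\le m-g$ on *the whole of one of the two balls*.

By (9), the first condition in (5) holds for $\Delta_hv$ with $E=4r^{\mu+\gamma}$. Therefore (6), evaluated at $z_0$, gives
$$G(r)\le G(r)-c_*cKr^{\mu'+\varepsilon/2+\varepsilon q}+Cr^{\mu+\gamma}+r^{\mu+\sigma}.$$
Since $\mu'+\varepsilon/2+\varepsilon q\le\mu+\gamma\le\mu+\sigma$, this is impossible for large universal $K$. ∎

**Corollary 7.** *If $v$ is entire and $|\Delta_hv|\le\eta\psi$ on $\mathbb H$ for all $|h|\le1$, then $|\Delta_hv|\le C\eta|h|\psi$ for all $|h|\le1$. In particular, each $v(\cdot,t)$ is locally Lipschitz, with $|\nabla v|\le C\eta\psi$.*

*Proof.* Suppose $|\Delta_hv|\le\eta'|h|^\mu\psi$ for $|h|\le1$. Apply Lemma 6 to $v(z_0+\cdot)/(\eta'\psi(z_0))$ for every $z_0\in\mathbb H$. This gives $|\Delta_hv|\le C\eta'|h|^{\mu+1/J}\psi$. Start from $\mu=0$ and repeat $J$ times. ∎

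**Lemma 8 (compactness).** *Let $\sigma_j\to\sigma$ in $[\sigma_0,2]$, and let $v_j$ be continuous on $\mathbb H$ with $v_j(0,t)=0$. Suppose that for each $R\ge1$, all large $j$ and all $|h|\le R$:*

* *$\pm\Delta_hv_j$ have $P(A_{j,R})$ in $Q_R$ with order $\sigma_j$, where $A_{j,R}\to0$ as $j\to\infty$;*
* *$|\Delta_hv_j|\le C_R(1+|x|)^{\gamma/2}$ on $\mathbb R^n\times[-R,0]$.*

*Then a subsequence converges locally uniformly on $\mathbb H$ to an entire function of order $\sigma$.*

*Proof.* Apply Lemma 6 with $\mu=0$ to multiples of translates of $v_j$. It shows that the $v_j$ are equicontinuous in $x$ on compact sets.

Let $w=\Delta_hv_j$ with $|h|\le1$, and let $(x_0,t)$ range over a compact set. By this equicontinuity and the growth bound, for every $\eta>0$,
$$|w(x,t)-w(x_0,t)|\le\eta+C_\eta|x-x_0|^\gamma\quad\text{for all }x,$$
uniformly for large $j$. Lemma 5, with $E=\eta+C_\eta r^\gamma$ and $r$ small, gives equicontinuity of these increments in $t$. Since $v_j(0,t)=0$, the value $v_j(x,t)$ is a sum of at most $|x|+1$ such increments. By Arzelà–Ascoli, a subsequence converges locally uniformly to some $v$.

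Suppose $\Delta_hv$ satisfies (5), and let $\eta>0$. For large $j$, the function $\Delta_hv_j$ satisfies (5) with $\sigma_j$, $m+\eta$, $E+\eta$ in place of $\sigma,m,E$. For large $|x|$ this follows from the growth bound, and for bounded $x$ from uniform convergence and continuity. Apply (6), then let $j\to\infty$ and $\eta\to0$. The same argument applies to $-\Delta_hv$. ∎

## 5. A Liouville theorem

Write
$$\Omega_v(z,r)=\sup_{|h|,|k|\le r}|\Delta_h\Delta_kv(z)|.$$

**Lemma 9.** *Let $\beta\le1+\gamma/2$ and $\rho\ge1$. Let $v\in C(\mathbb R^n)$ satisfy $\Omega_v(x,r)\le r^\beta$ for $|x|\le\rho$ and $r\ge1$. Put $a_i=v(e_i)-v(0)$. Then*
$$|\Delta_hv(x)-a\cdot h|\le C(1+|x|)^{\gamma/2}\quad\text{for }|h|\le1,\ |x|\le\rho.$$

*Proof.* Subtract an affine function so that $v(0)=v(e_i)=0$. Let $|v|$ attain its maximum over the segment $[0,e_i]$ at $y$, and let $y'$ be the nearer endpoint. Then $2y-y'$ lies on the segment and $|v(2y-y')-2v(y)|\le1$, so $|v(y)|\le1$. Since $|v(h+k)-v(h)-v(k)|\le1$ for $|h|,|k|\le1$, it follows that $|v|\le3n$ on $\overline B_1$.

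Iterating $\Delta_{2h}=2\Delta_h+\Delta_h^2$ gives
$$\Delta_h=2^{-j}\Delta_{2^jh}-\sum_{i=0}^{j-1}2^{-i-1}\Delta^2_{2^ih}.$$
Take the least $j\ge0$ with $|x|\le2^j$. Then
$$|\Delta_hv(x)-\Delta_hv(0)|\le\sum_{i=0}^j2^{i(\beta-1)}\le C2^{j\gamma/2}.\qquad∎$$

**Proposition 10.** *Let $v$ be entire and $0<\beta\le1$. If $\Omega_v(z,r)\le C_1r^\beta$ for all $z\in\mathbb H$ and $r\ge1$, then $v(x,t)=a\cdot x+v(0,t)$ for some $a\in\mathbb R^n$.*

*Proof.* We may assume $C_1=1$ and $v(0,t)=0$. For $R\ge1$, the function $v_R(x,t)=R^{-\beta}v(Rx,R^\sigma t)$ satisfies the same hypotheses.

**Step 1: the gradient is bounded.** Let $a_R(t)$ be the vector with components $\Delta_{e_i}v_R(0,t)$. By Lemma 9,
$$|\Delta_hv_R-a_R(t)\cdot h|\le C(1+|x|)^{\gamma/2}\quad\text{for }|h|\le1.$$
Apply Lemma 5 to $\Delta_{e_i}v_R$ at the origin, with $r\ge1$ and $E=Cr^\gamma$. It gives $|a_R(t)-a_R(0)|\le C(1+|t|^{\gamma/\sigma})$. So Corollary 7 applies to $v_R-a_R(0)\cdot x$ with $\eta=C$. Scaling back,
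$$\operatorname{ess\,osc}_{Q_R}\nabla v\le CR^{\beta-1}\quad\text{for all }R\ge1.$$
If $\beta<1$, this finishes the proof. If $\beta=1$, it shows that $\nabla v$ is bounded on $\mathbb H$. We assume $\beta=1$ from now on.

**Step 2: a ball where the gradient is nearly constant.** By Lemma 8, $v_R\to V$ locally uniformly along a sequence $R\to\infty$. The limit $V$ is entire and has bounded spatial gradient. Choose a Lebesgue point $(x_*,t_*)\in B_1\times(-2,-1)$ of $\nabla V$ with respect to parabolic cylinders, and let $a$ be its value there. For a function $F$ on $\mathbb H$ put
$$F^\rho(x,t)=\rho^{-1}\big(F(x_*+\rho x,t_*+\rho^\sigma t)-F(x_*,t_*+\rho^\sigma t)\big)-a\cdot x.$$
As $\rho\to0$, $\nabla V^\rho\to0$ in $L^1_{\rm loc}(\mathbb H)$. By Lemma 8, $V^\rho\to0$ locally uniformly.

For $|h|\le1$, the increments of $V^\rho$ and $(v_R)^\rho$ are bounded uniformly in $\rho$ and $R$, while $\psi\to\infty$ at infinity. So, given $\eta>0$, we can first fix $\rho\in(0,1)$ and then take $R$ large in the sequence to obtain
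$$|\Delta_h(v_R)^\rho|\le\eta\psi\quad\text{on }\mathbb H,\text{ for all }|h|\le1.$$
By Corollary 7, for all such $R$,
$$|\nabla v_R(\cdot,t_*)-a|\le C\eta\quad\text{a.e. in }B_\rho(x_*).\tag{10}$$

**Step 3: conclusion.** Suppose that for some unit vector $e$,
$$m=\operatorname{ess\,sup}\partial_ev>m'=\operatorname{ess\,inf}\partial_ev.$$
Replacing $e$ by $-e$ if necessary, assume $a\cdot e\le(m+m')/2$. Put $g=(m-m')/4$, and choose $\eta$ in (10) with $C\eta\le g$.

For $0<s<\rho/2$, the function $w=s^{-1}\Delta_{se}v_R$ has $P(0)$. It satisfies $w\le m$ everywhere, and $w\le m-g$ on $B_{\rho/2}(x_*)\times\{t_*\}$. Apply (6) at the origin with $r=|t_*|^{1/\sigma}\ge1$, $\delta=\rho/(2r)$ and $E=0$. We get
$$w\le m-c_1\quad\text{on }B_1\times[-1/2,0],$$
where $c_1>0$ is independent of $s$ and $R$. Letting $s\to0$ gives $\partial_ev\le m-c_1$ a.e. on $B_R\times[-R^\sigma/2,0]$. Since $R$ is arbitrarily large, this contradicts the definition of $m$. Hence $\nabla v$ is constant. ∎

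## 6. Proof of Theorem 1

Proposition 10 only covers exponents $\beta\le1$. We obtain an exponent above one by letting the exponent vary along the blow-up sequence.

**Proposition 11.** *There are universal $\alpha\in(0,1)$ and $C$ with the following property. Let $\sigma\in[\sigma_0,2)$ and $\theta\in[0,1]$. Let $u$ be bounded and continuous on $\mathbb H$, with $|\Delta_hu|\le|h|^\theta$ for all $h$. Suppose $\pm\Delta_hu$ are $|h|^\theta$-subsolutions in $Q_1$ for $|h|\le1$. Then*
$$\Omega_u(0,r)\le Cr^{\min\{\sigma+\theta,1+\alpha\}}\quad\text{for all }r>0.$$

*Proof.* Suppose not. Then for each $j\ge2$ there are $u_j,\sigma_j,\theta_j$ as above and $\varepsilon_j>0$ such that
$$\Omega_{u_j}(0,\varepsilon_j)\ge j\varepsilon_j^{\beta_j},\qquad\beta_j=\min\{\sigma_j+\theta_j,1+1/j\}.$$
Along a subsequence, $\sigma_j\to\sigma\in[\sigma_0,2]$ and $\beta_j\to\beta\in(0,1]$.

**Step 1: rescaling.** Let $d(z)=(1-\|z\|^\gamma)^{1/\gamma}$ on $Q_1$, with $\|\cdot\|$ of order $\sigma_j$. Define
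$$S_j=\sup_{z\in Q_1,\ r\ge\varepsilon_j}\big(d(z)/r\big)^{\beta_j}\Omega_{u_j}(z,r)\in[j,\infty).$$
Choose $z_j=(x_j,t_j)$ and $r_j$ at which at least half of this supremum is attained. Put $D_j=d(z_j)/r_j\le1/r_j$. Since $\Omega_{u_j}(z,r)\le2r^{\theta_j}$, we have $S_j\le4D_j^{\beta_j-\theta_j}$. As $0\le\beta_j-\theta_j\le\sigma_j$, it follows that $D_j\to\infty$ and $r_j\to0$.

Set
$$v_j(x,t)=S_j^{-1}D_j^{\beta_j}\,u_j(x_j+r_jx,t_j+r_j^{\sigma_j}t),\qquad\rho_j=2^{-2-1/\gamma}D_j.$$
By the definition of $S_j$ and the subadditivity of $\|z\|^\gamma$,
$$\Omega_{v_j}(0,1)\ge\tfrac12,\qquad\Omega_{v_j}(z,r)\le Cr^{\beta_j}\quad\text{for }z\in\mathbb H,\ \|z\|\le4\rho_j,\ r\ge1.\tag{11}$$
Moreover
$$|\Delta_hv_j|\le|h|^{\theta_j}D_j^{\sigma_j}/S_j\quad\text{on }\mathbb H,$$
and $\pm\Delta_hv_j$ are $(|h|^{\theta_j}/S_j)$-subsolutions in $Q_{4\rho_j}$ for $|h|\le1/r_j$.

**Step 2: truncation.** Let $a_j(t)$ have components $\Delta_{e_i}v_j(0,t)$, so that $|a_j|\le CD_j^{\sigma_j}/S_j$. Fix $\chi\in C_c^\infty(B_2)$ with $\chi=1$ on $B_1$, and put
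$$\ell_j=v_j(0,t)+a_j(t)\cdot x,\qquad\tilde v_j=\ell_j+\chi(x/\rho_j)(v_j-\ell_j).$$
Let $j$ be large, $t\ge-\rho_j^{\sigma_j}$ and $|h|\le1$. By (11) and Lemma 9, for $|x|\le4\rho_j$,
$$|\Delta_h(v_j-\ell_j)|\le C(1+|x|)^{\gamma/2},\quad\text{and hence}\quad|v_j-\ell_j|\le C(1+|x|)^{1+\gamma/2}.$$
Consequently,
$$|\Delta_h\tilde v_j-a_j(t)\cdot h|\le C(1+|x|)^{\gamma/2}\quad\text{for all }x\in\mathbb R^n.\tag{12}$$

Now fix $R\ge1$ and let $|h|\le R$. For $t\ge-\rho_j^{\sigma_j}$, the functions $\Delta_h\tilde v_j$ and $\Delta_hv_j$ agree when $|x|\le\rho_j-R$. Elsewhere they differ by at most $C_R(D_j^{\sigma_j}/S_j+\rho_j^{\gamma/2})$. By Lemma 3(a) with $I=M^+$, for large $j$ the functions $\pm\Delta_h\tilde v_j$ are $A_{j,R}$-subsolutions in $Q_{\rho_j/2}$, where
$$A_{j,R}=C_R\big(S_j^{-1}+\rho_j^{\gamma/2-\sigma_0}\big)\to0.$$
By Lemma 4 they have $P(A_{j,R})$ there.

**Step 3: the limit.** By (12) and Lemma 5, $a_j(t)-a_j(0)$ is bounded on each bounded time interval, uniformly for large $j$. Thus the functions
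$$\tilde v_j-v_j(0,t)-a_j(0)\cdot x$$
satisfy the hypotheses of Lemma 8. Let $v$ be an entire limit. By (11), $\Omega_v(z,r)\le Cr^\beta$ for all $z\in\mathbb H$ and $r\ge1$, and $\Omega_v(0,1)\ge1/2$. This contradicts Proposition 10. ∎

**Proof of (2).** Normalize so that $C_0=1$; the operator $\varphi\mapsto C_0^{-1}I(C_0\varphi)$ satisfies the same hypotheses. We prove (2) at each $(x_0,t_0)\in B_{7/8}\times[-3/4,0]$.

If $\theta=0$, first multiply $u$ by a cutoff in $C_c(B_1)$ that equals $1$ on $B_{31/32}$. The product is uniformly continuous for $t\ge-7/8$. By Lemma 3(a), it satisfies $-C\le u_t-Iu\le C$ in $B_{15/16}\times(-7/8,0]$.

For every $\theta\in[0,1]$, apply Lemma 3(b) to $u$ and its spatial translates. It shows that
$$c\,u\big(x_0+\rho x,\ t_0+\rho^\sigma\max\{t,-1\}\big)$$
satisfies the hypotheses of Proposition 11 for small universal $c,\rho>0$. Taking $k=-h$ in the definition of $\Omega$ gives (2) for $|h|\le\rho$. For $|h|>\rho$, it follows from boundedness.

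**Proof of (3).** We return to the original $u$, with $C_0=1$. Let $s<t$, and put
$$r=(t-s)^{1/\sigma},\qquad\Gamma=1+\int_r^1\rho^{\beta-\sigma-1}\,d\rho.$$
We may assume $r\le1/32$. Then $r^\beta\le Cr^\sigma\Gamma$.

For $\rho\le1/16$, let $u_\rho$ be the convolution of $u(\cdot,s)$ with a standard even mollifier supported in $B_\rho$. The second derivatives of the mollifier are even and have mean zero. So (2) gives
$$|u_\rho-u(\cdot,s)|\le C\rho^\beta,\qquad|D^2u_\rho|\le C\rho^{\beta-2}\quad\text{in }B_{7/8}.$$
Take $\chi\in C_c^\infty(B_{3/4})$ with $0\le\chi\le1$ and $\chi=1$ on $B_{2/3}$. By interpolation, for $\rho\le1/32$,
$$\|D^k(\chi u_\rho-\chi u_{2\rho})\|_\infty\le C\rho^{\beta-k},\qquad k=0,1,2.$$
Summing over $\rho=2^ir\le1/32$ and using (4), we obtain $|M^\pm(\chi u_r)|\le C\Gamma$.

Let $\zeta\ge0$ be smooth, equal to $0$ on $B_{1/2}$ and to $2$ outside $B_{2/3}$. For a large universal $C'$, the function
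$$\Psi(x,t')=\chi u_r(x)+\zeta(x)+C'r^\beta+C'\Gamma\,(t'-s)$$
satisfies $\partial_{t'}\Psi-I\Psi>1\ge f$. It lies above $u$ at time $s$ and outside $B_{2/3}$. Hence $u\le\Psi$ for $t'\ge s$, and so
$$u(x,t)-u(x,s)\le C\Gamma\,(t-s)\quad\text{for }x\in B_{1/2}.$$
The lower bound is proved in the same way. This completes the proof of Theorem 1. ∎

## 7. Proof of Theorem 2

We build two operators, each of which drives the base-$N$ digits of $x$ into its own set. A different multiscale construction was used in [JX] to disprove integral ABP estimates for $\mathcal L_0$, a class in which the Hölder estimate does hold.

It suffices to treat $n=1$. For $n\ge2$, use functions of $x_1$ only and add $-\sum_{i\ge2}(-\partial_i^2)^{\sigma/2}$ to the operator. Write
$$D_y\varphi(x)=\tfrac12\big(\varphi(x+y)+\varphi(x-y)\big)-\varphi(x).$$
In this section "periodic" means 1-periodic.

**Step 1: two sets.** Let $A_1$ be the set of nonzero squares modulo $13$, and $A_2=2A_1$ the set of nonsquares. The set $A_1+A_1$ is invariant under multiplication by nonzero squares. It contains $0=1+12$, the square $4=1+3$, and the nonsquare $2=1+1$. Hence $A_i+A_i=\mathbb Z/13\mathbb Z$ for $i=1,2$.

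The open periodic sets
$$Z_i=\mathbb Z+\bigcup_{a\in A_i}\tfrac1{13}\big(a-\tfrac13,a+\tfrac13\big)$$
have disjoint closures. Let $N>156$ be an integer, and $Y=[1,2]\cap N^{-1}\mathbb Z$.

For each $x$ and $i$ there is $y\in Y$ with $x\pm y\in Z_i$. Indeed, write $26x\equiv a+a'+s\pmod{13}$ with $a,a'\in A_i$ and $|s|\le1/2$. Then choose $y$ within $1/N$ of $(a+s/2)/13-x$ modulo $1$.

By a partition of unity, there are smooth periodic $c^i_y\ge0$ with $\sum_{y\in Y}c^i_y=1$, such that $x\pm y\in Z_i$ whenever $c^i_y(x)>0$. For an integer $K\ge1$ define
$$L^i\varphi(x)=\sum_{j=0}^KN^{j\sigma}\sum_{y\in Y}c^i_y(N^jx)\,D_{N^{-j}y}\varphi(x)+\sum_{j\in\mathbb Z\setminus[0,K]}N^{j\sigma}D_{N^{-j}}\varphi(x).$$
At each $x$, the $j$-th term has an even Lévy measure of mass $N^{j\sigma}$, supported in $\{N^{-j}\le|y|\le2N^{-j}\}$. So these operators, and their convex combinations, satisfy (G1)–(G3) with constants depending only on $N$ and $\sigma$.

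**Step 2: Lyapunov functions.** Fix smooth periodic $g_1,g_2\ge0$, independent of $N$, with $g_1+g_2=1$ and $g_i=0$ on $Z_i$. Put
$$\phi_i=N^{6g_i},\qquad P^i_k(x)=\prod_{l=0}^k\phi_i(N^lx),\qquad P^i_{-1}=1.$$
We claim that, if $N$ is large depending only on $\sigma$,
$$L^iP^i_k\le N^{k\sigma}\big(P^i_{k-1}-\tfrac12P^i_k\big)\quad\text{for }0\le k\le K.\tag{13}$$

We drop the index $i$. For $m=1,2$, the $m$-th derivative of $\log P_k$ is bounded by $CN^{mk}\log N$. Taylor's formula gives
$$D_yP_k\le CN^{2(k-j)}(\log N)^2P_k\quad\text{for }j>k,\ |y|\le2N^{-j}.\tag{14}$$
So the terms with $j>k$ contribute at most $CN^{k\sigma}N^{\sigma-2}(\log N)^2P_k$, provided $N^{\sigma-2}\le1/2$. The terms with $j<0$ vanish by periodicity.

Now let $0\le j\le k$ and $c_y(N^jx)>0$. The jumps $\pm N^{-j}y$ do not change the factors of $P_k$ with $l>j$, because $Ny\in\mathbb Z$. Both jumps turn the factor with $l=j$ into $1$. Applying (14) to $P_{j-1}$, we get
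$$D_{N^{-j}y}P_k\le P_k\Big(\frac1{\phi(N^jx)}-1+CN^{-2}(\log N)^2\Big).$$
For $j<k$ we discard the term $1/\phi-1\le0$. For $j=k$ this term contributes $P_{k-1}-P_k$. Altogether,
$$LP_k\le N^{k\sigma}\big(P_{k-1}-P_k+C_\sigma N^{\sigma-2}(\log N)^2P_k\big).$$
This proves (13) for large $N$. We fix such an $N$.

Define
$$W_i=\sum_{k=0}^K2^{-k}N^{-k\sigma}P^i_k.$$
These functions have three properties.

1. $L^iW_i\le1$, because the bounds (13) telescope.
2. $\max\{W_1,W_2\}>2^K$ everywhere. Indeed $P^1_KP^2_K=N^{6(K+1)}$, so the maximum is at least $2^{-K}N^{-2K}N^{3K}$.
3. $W_i(x_i)\le2$ at some point $x_i$. Indeed $Z_i$ contains an interval longer than $1/N$, so multiplication by $N$ maps $Z_i$ onto $\mathbb R/\mathbb Z$. Taking successive preimages gives $x_i$ with $N^lx_i\in Z_i$ for $0\le l\le K$.

**Step 3: an oscillating function.** By property 2, there is a smooth periodic $\zeta$ with values in $[0,1]$, equal to $1$ on $\{W_1\le2^K\}$ and to $0$ on $\{W_2\le2^K\}$. Let $L=\zeta L^1+(1-\zeta)L^2$. We claim that
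$$u-KLu=\zeta\tag{15}$$
has a periodic $C^2$ solution.

Write $L=L'+\mathcal J-\kappa$. Here $L'$ is the translation invariant Lévy generator formed by the terms with $j\notin[0,K]$. The operator $\mathcal J$ is a finite sum of translations, with smooth nonnegative coefficients whose sum is the constant $\kappa=\sum_{j=0}^KN^{j\sigma}$. Equation (15) becomes
$$u=(1+K\kappa-KL')^{-1}(\zeta+K\mathcal Ju).$$
The resolvent is convolution with a positive measure of mass $(1+K\kappa)^{-1}$. In the norm $\sum_{m=0}^2\varepsilon^m\|u^{(m)}\|_\infty$ we have $\|\mathcal J\|\le\kappa+O(\varepsilon)$. So the right side is a contraction for small $\varepsilon$, which proves the claim. The maximum principle gives $0\le u\le1$.

Suppose $u-2^{-K}(W_2+K)$ has a positive maximum. At the maximum point $W_2<2^K$, so $\zeta=0$ and $L=L^2$ there. Then, at that point,
$$u=KL^2u\le K2^{-K}L^2W_2\le K2^{-K},$$
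a contradiction. Thus $u\le2^{-K}(W_2+K)$. In the same way, $1-u\le2^{-K}(W_1+K)$. By property 3,
$$\operatorname{osc}u\ge1-2^{1-K}(K+2).$$

**Step 4: removing the right-hand side.** Let $\hat u(x)=u(K^{1/\sigma}x)$, and let $\hat L$ be the correspondingly rescaled operator, which has the same ellipticity constants. By (15), $|\hat L\hat u|\le1$. The period of $\hat u$ is $K^{-1/\sigma}$, so $\operatorname{osc}_{B_r}\hat u\to1$ for every $r>0$.

Choose $u_K\in C^2(\mathbb R)$ with values in $[-1,2]$ such that
$$u_K=\hat u\ \text{ for }|x|\le2,\qquad u_K=2\ \text{ for }4\le|x|\le6,\qquad u_K=-1\ \text{ for }8\le|x|\le10.$$
On $[-1,1]$, the function $F=\hat Lu_K$ is continuous, and by (G1) it is bounded independently of $K$. On this interval we also have
$$D_5u_K=2-u_K\ge1,\qquad D_9u_K=-(1+u_K)\le-1.$$
Writing $F=F_+-F_-$, define
$$L_{K,x}=\hat L_x+\frac{F_-(x)}{2-u_K(x)}\,D_5+\frac{F_+(x)}{1+u_K(x)}\,D_9,$$
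where $\hat L_x$ is $\hat L$ with its coefficients frozen at $x$. Then $L_{K,x}u_K(x)=0$ in $B_1$.

The two added terms increase $\Lambda$ by an amount independent of $K$. The Lévy measure of $L_{K,x}$ depends on $x$ only through the continuous weights of finitely many atoms. This proves Theorem 2. ∎
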